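\documentclass[a4paper,12pt]{article}

\usepackage[margin=1.05in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sint}{\operatorname{int}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\CH}{\mathit{CH}}
\newcommand{\wtd}{\widetilde}
\renewcommand{\d}{\mathrm{d}}

\title{Examples of exotic universal covers and exotic leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We ask whether an exotic $\R^4$ can be obtained from a closed manifold, either as a covering space or as a leaf.
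We first construct a compact $4$-manifold, homotopy equivalent to a circle, whose interior is covered by an exotic $\R^4$.
From it we obtain a closed aspherical smooth $4$-manifold whose universal cover is an exotic $\R^4$, which answers a question of Gompf from Kirby's problem list.
We also obtain a real-analytic codimension-$1$ foliation of a closed $5$-manifold in which every leaf but one is an exotic $\R^4$. This disproves the folklore conjecture that such manifolds are never leaves.
\end{abstract}

\section*{Introduction}

An \emph{exotic $\R^4$} is a smooth manifold which is homeomorphic, but not diffeomorphic, to $\R^4$.
There are uncountably many of them \cite{Tau87}, even among the open subsets of the standard $\R^4$ \cite{DF92}.
They are produced by infinite constructions, and one would like to know whether such a construction can be folded up into a compact object.

One way of doing so is by a covering map.
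There are only countably many closed smooth manifolds, so most exotic $\R^4$'s cover none of them, and Taylor \cite{Tay97} found explicit examples which cover no compact manifold.
Gompf constructed exotic $\R^4$'s with many symmetries, including free actions of infinite groups, but the quotients are not compact \cite{Gom93,Gom18}.
More recently Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS24} found closed aspherical $4$-manifolds which are homeomorphic but not diffeomorphic. Their examples are covered by the standard $\R^4$.

Another way is by a foliation, as in the realization problem of Sondow \cite{Son75}.
Every open surface is a leaf of a codimension-$1$ foliation of a closed manifold \cite{CC87}, and this fails from dimension $3$ on \cite{Ghy85}.
Meni\~no Cot\'on and Schweitzer \cite{MCS18a,MCS18b} proved that uncountably many exotic $\R^4$'s are not leaves of any $C^2$ foliation of this kind. They also record a conjecture from the 1990s, according to which no exotic $\R^4$ is a leaf of a foliation of a compact manifold.
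On the positive side, every manifold is a leaf of a compact lamination \cite{AB17}, but the ambient space is then not required to be a manifold.

We are thus led to two questions, both of which were, to our knowledge, open:
\begin{enumerate}[label=Q\arabic*.,ref=Q\arabic*]
\item\label{Q1} Does some exotic $\R^4$ cover a closed smooth manifold? (Gompf, \cite[Problem 4.79]{Kir97}.)
\item\label{Q2} Is some exotic $\R^4$ diffeomorphic to a leaf of a codimension-$1$ foliation of a closed manifold?
\end{enumerate}

The answer to both is yes. The common source of the two answers is the following example.

\begin{thm}\label{thm:cyclic}
There is a compact smooth $4$-manifold $X$ with boundary, homotopy equivalent to a circle, such that the universal cover of $\sint X$ is an exotic $\R^4$.
\end{thm}

Reflecting $X$ in the faces of a cell decomposition of its boundary settles Question \ref{Q1}:

\begin{thm}\label{thm:cover}
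There is a closed aspherical smooth $4$-manifold whose universal cover is an exotic $\R^4$.
\end{thm}

Lifting any Riemannian metric from the quotient, we get:

\begin{cor}
Some exotic $\R^4$ carries a complete Riemannian metric whose isometry group acts cocompactly.
\end{cor}

For Question \ref{Q2} we combine $X$ with an irrational rotation of the circle. The resulting foliation has the best possible regularity.

\begin{thm}\label{thm:leaf}
There is a real-analytic codimension-$1$ foliation of a closed $5$-manifold which has exactly one compact leaf, and whose other leaves are all diffeomorphic to the exotic $\R^4$ of Theorem \ref{thm:cyclic}.
\end{thm}

The construction has a parallel in the work of Gironella and Toussaint \cite{GT21} on symplectic leaves.
They mark Euclidean space by blowing up points, and exploit the fact that a compact ambient manifold forces the marks to recur.
A single blowup, or infinitely many of different sizes, gives a symplectic non-leaf. By contrast, infinitely many \emph{identical} blowups can be realized in a dense leaf of an irrational foliation.
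In our setting, the analogous mark is the slice disc complement at the core of the exotic $\R^4$ of Bi\v{z}aca and Gompf \cite{BG96}, and we repeat it identically along an infinite cyclic cover.

Unlike a blowup, this mark is not a compact modification of $\R^4$: it only becomes a Euclidean space once an infinite Casson handle is attached to it.
If each copy had its own Casson handle, as in an infinite end sum, the fundamental domain would be infinitely complicated.
The new step is to let all the copies \emph{share} one bi-infinite Casson tower.
We then show that, as seen from any one copy, all the others can be absorbed in a collar of the boundary, so that they cannot undo its exoticness.
The theorem of \cite{BG96} is the only input from gauge theory.

Every compact subset of our examples embeds in the standard $\R^4$. In particular we say nothing about large exotic $\R^4$'s, which are the ones treated in \cite{Tay97,MCS18a}.

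\paragraph*{Outline}
Section \ref{sec:casson} collects the facts on Casson handles that we use.
In Section \ref{sec:absorb} we introduce absorbable manifolds and show that a slice disc complement with one kinky handle attached is absorbable.
Section \ref{sec:cyclic} contains the construction of $X$ and the proof of Theorem \ref{thm:cyclic}.
Theorems \ref{thm:cover} and \ref{thm:leaf} are proved in Sections \ref{sec:reflections} and \ref{sec:leaves} respectively.

\section{Casson handles and exotic $\R^4$'s}
\label{sec:casson}

Manifolds and embeddings are smooth unless we say otherwise, and corners are rounded without mention. We write $\sint Z=Z\setminus\partial Z$ and $I=[0,1]$.

A \emph{solid torus} in the boundary of a $4$-manifold $Z$ is an embedding $s\colon S^1\times D^2\to\partial Z$. We use the same letter for its image, and we always glue two solid tori by means of their parametrizations.
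The standard $2$-handle is $H=D^2\times D^2$, with attaching region $S^1\times D^2$. The result of attaching it along $s$ is denoted $Z\cup_s H$.

Let $T$ be the \emph{kinky handle} with one positive kink, that is, a $2$-handle with one positive self-plumbing.
Its boundary contains two disjoint solid tori: the \emph{attaching region} $a$ and the \emph{tip} $b$, each with its standard framing.
They have the following properties; see \cite{Cas86}, \cite[Section 2]{Fre82} or \cite[Chapter 6]{GS99}.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} There is a diffeomorphism $T\cong S^1\times D^3$ taking the core of $b$ to a circle $S^1\times\{\mathrm{pt}\}$.
\item\label{T2} There is a diffeomorphism $T\cup_b H\cong H$ taking $a$ to the attaching region of $H$, as parametrized solid tori.
\item\label{T3} $T$ is obtained from a collar $a\times I$ by attaching a $1$-handle $h^1$ and then a $2$-handle, whose attaching circle is freely homotopic in $(a\times I)\cup h^1$ to the core of $a$.
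\end{enumerate}
Property \ref{T3} can be read off the usual Kirby diagram, in which the attaching circle of the $2$-handle forms a Whitehead link with the dotted circle.

The simplest \emph{Casson handle} is the infinite union
\[
\CH=T_1\cup T_2\cup T_3\cup\dots
\]
of copies of $T$, where the attaching region of $T_{j+1}$ is glued to the tip of $T_j$. The parametrizations are chosen so that this respects orientations, and all the kinks are then positive.
We keep the whole boundary of $\CH$, and we write $Z\cup_s\CH$ for the result of gluing the attaching region of $T_1$ to $s$.
Freedman proved that an open Casson handle is homeomorphic to an open $2$-handle, relative to the attaching region. We use this in the following form.

\begin{thm}[{\cite[Theorem 1.1]{Fre82}}]\label{thm:freedman}
Let $s_1,\dots,s_n$ be disjoint solid tori in the boundary of a $4$-manifold $Z$. Attaching a copy of $\CH$ along each $s_i$, or a copy of $H$ along each $s_i$, gives manifolds with homeomorphic interiors.
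\end{thm}

Let now $\Delta\subset D^4$ be a slice disc, i.e.\ a properly embedded smooth $2$-disc, and let $K$ be the complement of an open tubular neighborhood of $\Delta$.
The closed neighborhood is a $2$-handle attached to $K$ along a solid torus $m$, which is a $0$-framed meridian of the knot $\partial\Delta$. Thus
\begin{equation}\label{eq:K}
K\cup_m H\cong D^4 .
\end{equation}
By Theorem \ref{thm:freedman}, the manifold
\[
R(\Delta):=\sint\,(K\cup_m\CH)
\]
is homeomorphic to $\R^4$.

\begin{thm}[{\cite{BG96}; see also \cite[Section 9.3]{GS99}}]\label{thm:BG}
There is a slice disc $\Delta$ for which $R(\Delta)$ is not diffeomorphic to $\R^4$.
\end{thm}

The disc in question is a ribbon disc for the pretzel knot $9_{46}$, but nothing about it will matter to us.

We shall recognize $\R^4$ through its compact subsets.
Recall that a smooth manifold has a compatible PL structure, unique up to PL homeomorphism, and that every PL $4$-manifold is smoothable \cite{HM74}.

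\begin{lemma}\label{lem:recognition}
Let $V$ be a smooth $4$-manifold without boundary.
\begin{enumerate}[label=(\roman*)]
\item If every compact subset of $V$ lies in an open set homeomorphic to $\R^4$, then $V$ is homeomorphic to $\R^4$.
\item $V$ is diffeomorphic to $\R^4$ if and only if every compact subset of $V$ lies in the interior of a smoothly embedded closed $4$-ball. The same holds with PL balls in place of smooth ones.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $V$ is an increasing union of open $4$-cells, so Brown's theorem \cite{Bro61} applies.

In (ii) the conditions are clearly necessary. If one of them holds, then $V$ is a union of closed balls, each in the interior of the next.
The region between two consecutive balls is $S^3\times I$, by the disc theorem in the smooth case and by the annulus theorem \cite[Chapter 3]{RS72} in the PL case.
Hence $V$ is diffeomorphic, respectively PL homeomorphic, to $\R^4$. In the latter case it is also diffeomorphic to $\R^4$ by \cite{Mun60}.
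\end{proof}

\section{Absorbable manifolds}
\label{sec:absorb}

By Lemma \ref{lem:recognition}, an exotic $\R^4$ contains a compact set which lies in no smooth ball.
Such a set may well lie in a ball of a larger manifold. The next notion singles out enlargements for which this cannot happen.

\begin{definition}\label{def:absorbable}
Let $Q$ be a compact $4$-manifold and $s$ a solid torus in $\partial Q$.
The pair $(Q,s)$ is \emph{absorbable} if the following holds. Whenever $Q$ is glued along $s$ to a solid torus in the boundary of a $4$-manifold $Z$, and $C\subset\sint Z$ is compact, there is an embedding
\[
\sint\,(Z\cup_s Q)\longrightarrow\sint Z
\]
which restricts to the identity on $C$.
\end{definition}

\begin{lemma}\label{lem:collar}
Suppose that a diffeomorphism $Q\cong S^1\times D^3$ takes the core of $s$ to a circle isotopic in $S^1\times S^2$ to $S^1\times\{\mathrm{pt}\}$.
Then there is a diffeomorphism $Q\cong S^1\times D^2\times I$ under which $s$ becomes the inclusion of $S^1\times D^2\times\{0\}$. In particular, $(Q,s)$ is absorbable.
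\end{lemma}

\begin{proof}
By uniqueness of tubular neighborhoods, some diffeomorphism $Q\cong S^1\times D^2\times I$ maps the image of $s$ onto $S^1\times D^2\times\{0\}$.
We correct the parametrization by composing with $\varphi\times\mathrm{id}_I$, for a suitable diffeomorphism $\varphi$ of $S^1\times D^2$.
Gluing $Q$ to $Z$ therefore just adds an external collar over a part of $\partial Z$. This collar can be pushed into $Z$ by a diffeomorphism supported away from $C$.
\end{proof}

The mark that we are going to repeat is the slice disc complement together with the first stage of its Casson handle:
\[
E:=K\cup_{m=a}T .
\]
We denote by $e\subset\partial E$ the tip of this copy of $T$. From \ref{T2}, \eqref{eq:K} and the definition of $\CH$ we get
\begin{equation}\label{eq:E}
E\cup_e H\cong D^4,\qquad \sint\,(E\cup_e\CH)=R(\Delta).
\end{equation}

\begin{prop}\label{prop:absorb}
For every slice disc $\Delta$, the pair $(E,e)$ is absorbable.
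\end{prop}

The manifold $E$ is the complement of a slice disc for the Whitehead double of $\partial\Delta$, and the point is that this disc is half of an unknotted $2$-sphere. That observation goes back to Gordon and Sumners \cite{GoS75}. We give a proof in the form that we need.

\begin{proof}
We first determine the $5$-manifold $E\times I$. We use repeatedly that homotopic embedded circles in a $4$-manifold are isotopic.

By \ref{T3}, $E$ is obtained from $K$ by attaching a $1$-handle $h^1$ and a $2$-handle, along a circle $\gamma$ which is homotopic in $K\cup h^1$ to the core $\mu$ of $m$.
Thus $E\times I$ is obtained from $(K\cup h^1)\times I$ by attaching a $5$-dimensional $2$-handle along $\gamma$.
The boundary of $(K\cup h^1)\times I$ contains the face $(K\cup h^1)\times\{1\}$, into which both circles can be pushed.
So $\gamma$ is homotopic, hence isotopic, to $\mu$ in this boundary.
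We may take $\mu$ disjoint from the $1$-handle, and attach the $2$-handle first. This gives
\[
E\times I\cong V\cup(\text{$1$-handle}),
\]
where $V$ is $K\times I$ with a $2$-handle attached along $\mu$, with some framing.
By \eqref{eq:K}, $V$ is simply connected. Hence $\pi_1(E)\cong\Z$, with generator an embedded circle $\lambda\subset\partial(E\times I)$ which runs once over the $1$-handle.

Since $E\cup_eH$ is simply connected, the core $\varepsilon$ of $e$ also generates $\pi_1(E)$.
In particular $\pi_1(\partial E)\to\pi_1(E)$ is onto. As $\partial(E\times I)$ is the double of $E$, van Kampen's theorem shows that its inclusion in $E\times I$ is an isomorphism on $\pi_1$.
Therefore $\varepsilon\times\{1/2\}$ is isotopic to $\lambda$ in $\partial(E\times I)$, up to orientation.

Now $(E\cup_eH)\times I$ is obtained from $E\times I$ by attaching a $2$-handle along $\varepsilon\times\{1/2\}$. By what we have just seen, this handle cancels the $1$-handle. Using \eqref{eq:E} we find
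\[
V\cong(E\cup_eH)\times I\cong D^5 .
\]
As $E\subset D^4$ is orientable, it follows that $E\times I\cong S^1\times D^4$. Moreover, we can choose the diffeomorphism $\partial(E\times I)\cong S^1\times S^3$ so that it takes $\varepsilon\times\{1/2\}$ to $S^1\times\{\mathrm{pt}\}$.

The subset $e\times I\subset\partial E\times I$ is a tubular neighborhood of this circle. Let $Q$ be the closure of its complement in $\partial(E\times I)$.
By uniqueness of tubular neighborhoods, there is a diffeomorphism $Q\cong S^1\times D^3$ which takes $\varepsilon\times\{0\}\subset\partial Q$ to a section of $S^1\times S^2\to S^1$.
Every section is isotopic to a constant one, because $S^2$ is simply connected. So $(Q,e\times\{0\})$ is absorbable by Lemma \ref{lem:collar}.

Finally, $Q$ contains $E\times\{0\}$. For any $Z$ as in Definition \ref{def:absorbable}, the manifold $\sint(Z\cup_eE)$ is then an open subset of $\sint(Z\cup_{e\times\{0\}}Q)$, and the proposition follows.
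\end{proof}

\section{An exotic infinite cyclic cover}
\label{sec:cyclic}

The purpose of this section is to prove Theorem \ref{thm:cyclic}.
We start by splitting the tip of $T$ in two, so that one half can receive the next kinky handle and the other a copy of $E$.

Regard $D^2$ as the unit disc in $\mathbb{C}$ and define two disjoint solid tori inside $b$ by
\[
b'(\theta,z)=b\bigl(\theta,\tfrac12+\tfrac14 z\bigr),\qquad
b''(\theta,z)=b\bigl(\theta,-\tfrac12+\tfrac14\bar z\bigr).
\]
The solid torus $b'$ is isotopic to $b$ away from $a$. We may therefore use $b'$ instead of $b$ both in \ref{T2} and in the definition of $\CH$.

By \ref{T1} and Lemma \ref{lem:collar}, $T$ is the product of $S^1$ with a $3$-ball, in such a way that $b'$ and $b''$ are the products of $S^1$ with two disjoint parametrized discs in the boundary of that ball.
These discs have opposite orientations, just like the two ends of $D^2\times I$. The disc theorem in $S^2$ then gives a diffeomorphism
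\begin{equation}\label{eq:product}
(T,\,b'',\,b')\cong\bigl(S^1\times D^2\times I,\ S^1\times D^2\times\{0\},\ S^1\times D^2\times\{1\}\bigr)
\end{equation}
which respects the parametrizations.

\begin{definition}\label{def:X}
The \emph{block} associated to a slice disc $\Delta$ is
\[
B:=T\cup_{b''=e}E .
\]
Its boundary contains the disjoint solid tori $a$ and $b'$ of $T$. We let $X$ be the compact $4$-manifold obtained from $B$ by gluing $a$ to $b'$.
\end{definition}

The manifold $X$ has an obvious infinite cyclic cover
\[
\wtd X=\bigcup_{j\in\Z}B_j,\qquad B_j=T_j\cup E_j,\qquad a_{j+1}=b'_j .
\]
In words, $\wtd X$ is a bi-infinite tower of kinky handles, with a copy of $E$ hanging from each stage.
For $k\geq0$ we consider the submanifolds
\[
P_k:=B_{-k}\cup\dots\cup B_k,\qquad
Z_k:=P_k\cup T_{k+1}\cup T_{k+2}\cup\dots=P_k\cup_{b'_k}\CH .
\]
The $P_k$ are compact, and every compact subset of $\wtd X$ has a neighborhood which, for all large $k$, lies in $P_k$ and misses $b'_k$.

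Two facts about these submanifolds are needed. The first controls the topology of $\wtd X$, and the second its smooth structure.

\begin{lemma}\label{lem:ball}
For every $k\geq 0$, the manifold $P_k\cup_{b'_k}H$ is diffeomorphic to $D^4$.
\end{lemma}

\begin{lemma}\label{lem:retract}
The interior of $Z_0$ is diffeomorphic to $R(\Delta)$. For every $k\geq0$ and every compact $C\subset\sint Z_0$, there is an embedding $\sint Z_k\to\sint Z_0$ which is the identity on $C$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:ball}]
We claim that $B$ shares property \ref{T2} with $T$: there is a diffeomorphism $B\cup_{b'}H\cong H$ taking $a$ to the attaching region.
Applying the claim to $B_k,B_{k-1},\dots,B_{-k}$ in turn gives $P_k\cup_{b'_k}H\cong H$, as required.

To prove the claim, let $Z=T\cup_{b'}H$, so that $B\cup_{b'}H=Z\cup_{b''=e}E$.
Join the core of $b''$ to a longitude of $b'$ by an annulus of the form $S^1\times(\text{arc})$ inside $b$, and cap this annulus with a parallel copy of the core of $H$.
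We obtain a disc in $\partial Z\setminus a$ which is bounded by the core of $b''$ and induces its framing.
Hence $b''$ is a $0$-framed unknot inside a $3$-ball in $\partial Z\setminus a$.

The attaching region of $H$ is also a $0$-framed unknot, in $\partial H\cong S^3$.
We can therefore identify $Z$ with a boundary connected sum $Z\natural H$, keeping $a$ fixed, in such a way that $b''$ becomes the attaching region of the summand $H$. By \eqref{eq:E},
\[
Z\cup_{b''=e}E\;\cong\;Z\natural(H\cup_eE)\;\cong\;Z\natural D^4\;\cong\;Z ,
\]
and all these diffeomorphisms fix $a$. The claim now follows from \ref{T2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:retract}]
By \eqref{eq:product}, $B$ is $E$ with an external collar attached along $e$, and $b'$ is the far end of this collar.
So $(B,b')\cong(E,e)$, and
\[
\sint Z_0=\sint\,(B_0\cup_{b'_0}\CH)\cong\sint\,(E\cup_e\CH)=R(\Delta).
\]

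Next, $Z_k$ is obtained from $Z_0$ by attaching the pieces
\[
E_1,\ \dots,\ E_k,\qquad T_{-1},\ E_{-1},\quad T_{-2},\ E_{-2},\quad\dots,\quad T_{-k},\ E_{-k},
\]
in this order. Each piece meets the union of $Z_0$ and the earlier pieces in a single solid torus.
For a copy of $E$ this solid torus is $e$. For $T_{-j}$ it is $b'_{-j}$, which is glued to $a_{-j+1}$.

The pair $(E,e)$ is absorbable by Proposition \ref{prop:absorb}, and so is $(T,b')$ by \eqref{eq:product} and Lemma \ref{lem:collar}.
Hence the interior of each stage embeds in the interior of the previous one, by an embedding which is the identity on $C$. It remains to compose these finitely many embeddings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cyclic}]
Let $X$ be built from the disc $\Delta$ of Theorem \ref{thm:BG}.

By Lemma \ref{lem:ball} and Theorem \ref{thm:freedman}, each $\sint Z_k$ is homeomorphic to $\R^4$.
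These open sets increase with $k$ and exhaust $\sint\wtd X$, which is then homeomorphic to $\R^4$ by Lemma \ref{lem:recognition}.
In particular $\wtd X$ is contractible. So it is the universal cover of $X$, and $X$ is a $K(\Z,1)$.

Suppose that $\sint\wtd X$ is diffeomorphic to $\R^4$, and let $C\subset\sint Z_0$ be compact.
Then $C$ lies in the interior of a smooth closed ball $Y\subset\sint\wtd X$, and $Y\subset\sint Z_k$ for some $k$.
The embedding of Lemma \ref{lem:retract} takes $Y$ to a smooth ball in $\sint Z_0$ which still contains $C$ in its interior.
Since $C$ was arbitrary, Lemma \ref{lem:recognition} shows that $\sint Z_0\cong R(\Delta)$ is diffeomorphic to $\R^4$. This contradicts Theorem \ref{thm:BG}.
\end{proof}

\begin{remark}
The argument applies to every slice disc $\Delta$ for which $R(\Delta)$ is exotic, and so do those of the next two sections.
\end{remark}

\section{Exotic universal covers via reflections}
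\label{sec:reflections}

We now close up $X$ by means of the reflection trick of Davis \cite{Dav83}, \cite[Chapter 11]{Dav08}.
The description of the universal cover as a union of boundary connected sums is also due to Davis. It was used in \cite{DHHRS24} to show that the universal covers considered there are standard.
Throughout this section we work in the PL category, with a triangulation of $X$ in which $T$, $E$ and the solid tori along which they are glued are subcomplexes.

Let $L$ be the barycentric subdivision of the triangulation of $\partial X$, and let $\wtd L$ be its lift to $\partial\wtd X$. Denote their vertex sets by $S$ and $\wtd S$.
Being a barycentric subdivision, $\wtd L$ is a flag complex: pairwise adjacent vertices span a simplex.
For $s\in\wtd S$ let $F_s\subset\partial\wtd X$ be the $3$-cell dual to $s$, and for $x\in\wtd X$ put
\[
\wtd S(x)=\{s\in\wtd S\mid x\in F_s\}.
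\]
This set is empty if $x$ is an interior point, and spans a simplex of $\wtd L$ otherwise.

Let $W$ be the right-angled Coxeter group with generating set $\wtd S$ and relations $s^2=1$ for all $s$, and $st=ts$ whenever $s$ and $t$ are adjacent.
We write $\ell$ for the word length, and $W_J$ for the subgroup generated by $J\subset\wtd S$. Define
\[
U:=(W\times\wtd X)/\!\sim,\qquad (w,x)\sim(w',x)\iff w^{-1}w'\in W_{\wtd S(x)} .
\]
The images $w\wtd X$ of the sets $\{w\}\times\wtd X$ are the \emph{chambers}, and they form a locally finite cover of $U$. We identify $\wtd X$ with the chamber of $w=1$.

If $\wtd S(x)$ has $r$ elements, then near $x$ the manifold $\wtd X$, with its faces $F_s$, is PL homeomorphic to $[0,\infty)^r\times\R^{4-r}$ with its coordinate faces.
The $2^r$ chambers through $x$ fit together like the orthants. Hence $U$ is a connected PL $4$-manifold without boundary.

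\begin{lemma}\label{lem:quotient}
$U$ is a covering space of a closed PL $4$-manifold $M$.
\end{lemma}

\begin{proof}
The deck group $\Z$ of $\wtd X\to X$ permutes $\wtd S$, and so acts on $W$.
The semidirect product $W\rtimes\Z$ acts on $U$ by PL homeomorphisms, properly and with compact quotient $X$.
As $\Z$ acts freely on $\wtd X$, the stabilizer of $x\in\wtd X$ is $W_{\wtd S(x)}\cong(\Z/2)^{\wtd S(x)}$, and every point stabilizer is conjugate to one of these.

Consider the homomorphism $W\rtimes\Z\to(\Z/2)^S$ which kills $\Z$ and sends $s\in\wtd S$ to the basis element given by its image in $S$.
The vertices of a simplex of $\wtd L$ have distinct images in $S$, so this homomorphism is injective on each stabilizer.
Its kernel $\Gamma$ therefore has finite index and acts freely. We take $M=U/\Gamma$.
\end{proof}

For $w\in W$ let $\In(w)=\{s\in\wtd S\mid\ell(ws)<\ell(w)\}$. We recall two facts about Coxeter groups from \cite[Sections 4.3 and 4.7]{Dav08}:
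\begin{itemize}
\item each coset $wW_J$ has a unique shortest element, and this element is $w$ if and only if $\In(w)\cap J=\emptyset$;
\item the subgroup generated by $\In(w)$ is finite.
\end{itemize}
In our case the second fact says that the elements of $\In(w)$ are pairwise adjacent. For $w\neq1$ they thus span a simplex of $\wtd L$.

\begin{lemma}[Davis]\label{lem:davis}
Let $Y\subset U$ be compact. There are distinct elements $w_1=1,w_2,\dots,w_n$ of $W$ such that the sets $\Omega_i=w_1\wtd X\cup\dots\cup w_i\wtd X$ have the following properties:
\begin{enumerate}[label=(\roman*)]
\item $\Omega_n$ is a neighborhood of $Y$;
\item each $\Omega_i$ is a PL manifold with boundary;
\item for $i\geq2$, the intersection $G_i=\Omega_{i-1}\cap w_i\wtd X$ is a PL $3$-ball, contained in the boundaries of both $\Omega_{i-1}$ and $w_i\wtd X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a non-empty finite set $A\subset W$ whose chambers cover a neighborhood of $Y$.
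Enlarge it so that $ws\in A$ whenever $w\in A$ and $s\in\In(w)$. It stays finite, since each $\In(w)$ is finite and the length drops at each step.
List its elements $w_1,\dots,w_n$ by non-decreasing length. We claim that, for $i\geq2$,
\[
G_i=w_i\Bigl(\,\bigcup_{s\in\In(w_i)}F_s\Bigr).
\]
If $s\in\In(w_i)$, then $w_is$ comes before $w_i$ in the list, and its chamber contains $w_iF_s$.
Conversely, suppose that $w_ix\in w_j\wtd X$ with $j<i$. Then $w_j$ is another element of the coset $w_iW_{\wtd S(x)}$, and $\ell(w_j)\leq\ell(w_i)$.
So $w_i$ is not the shortest element of this coset, which means that $x\in F_s$ for some $s\in\In(w_i)$. This proves the claim.

The union of the cells dual to the vertices of a simplex is a regular neighborhood of that simplex in $\partial\wtd X$. Hence $G_i$ is a PL $3$-ball in the boundary of $w_i\wtd X$.
Assume inductively that $\Omega_{i-1}$ is a PL manifold. Every point of $G_i$ is a limit of interior points of $w_i\wtd X$, and these do not belong to $\Omega_{i-1}$. Thus $G_i\subset\partial\Omega_{i-1}$, and $\Omega_i$ is again a PL manifold.
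\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Choose a smoothing of the closed PL manifold $M$ of Lemma \ref{lem:quotient}, and lift it to $U$.
It is enough to show that $U$ is an exotic $\R^4$, for then $M$ is aspherical and $U$ is its universal cover.

Given a compact set $Y\subset U$, let $w_1,\dots,w_n$ and $G_2,\dots,G_n$ be as in Lemma \ref{lem:davis}.
Fix $k$ so large that the compact set
\[
\bigl\{x\in\wtd X\ \big|\ w_ix\in Y\cup G_2\cup\dots\cup G_n\ \text{for some } i\bigr\}
\]
has a neighborhood in $\wtd X$ which lies in $P_k$ and misses $b'_k$.
Then $w_1P_k\cup\dots\cup w_nP_k$ is a neighborhood of $Y$. It is obtained by gluing the $w_iP_k$ one after the other along the $3$-balls $G_i$, which miss all the solid tori $w_jb'_k$.

Let $\widehat P_i$ be the abstract manifold obtained from $w_iP_k$ by attaching a $2$-handle along $w_ib'_k$. By Lemma \ref{lem:ball} it is a $4$-ball, and for $i\geq 2$ its boundary contains $G_i$.
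We shall use the following standard fact \cite[Chapter 3]{RS72}. Gluing a PL $4$-ball to a PL $4$-manifold, along a $3$-ball in their boundaries, does not change the manifold, and the PL homeomorphism can be taken to be the identity on any given compact subset of the interior.

\smallskip
\emph{$U$ is homeomorphic to $\R^4$.}
By the fact just recalled, gluing $\widehat P_1,\dots,\widehat P_n$ successively along the $G_i$ gives a $4$-ball.
Replacing the $n$ attached $2$-handles by copies of $\CH$ turns this ball into the submanifold $w_1Z_k\cup\dots\cup w_nZ_k$ of $U$.
By Theorem \ref{thm:freedman}, the interior of this submanifold is homeomorphic to $\R^4$, and it contains $Y$.
As $Y$ was arbitrary, Lemma \ref{lem:recognition} applies.

\smallskip
\emph{$U$ is not diffeomorphic to $\R^4$.}
Suppose that it is, and let $C\subset\sint\wtd X$ be compact.
By Lemma \ref{lem:recognition} we can take for $Y$ a PL $4$-ball which contains $C$ in its interior. Then $Y$ lies in the interior of
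\[
\wtd X\cup w_2P_k\cup\dots\cup w_nP_k\ \subset\ \wtd X\cup_{G_2}\widehat P_2\cup_{G_3}\dots\cup_{G_n}\widehat P_n .
\]
The manifold on the right is PL homeomorphic to $\wtd X$ by a homeomorphism which is the identity on $C$.
The image of $Y$ is a PL ball in $\sint\wtd X$ which contains $C$ in its interior.
Since $C$ was arbitrary, Lemma \ref{lem:recognition} shows that $\sint\wtd X$ is diffeomorphic to $\R^4$. This contradicts Theorem \ref{thm:cyclic}.
\end{proof}

\section{Exotic leaves via turbulization}
\label{sec:leaves}

It remains to realize $\sint\wtd X$ as a leaf. We combine two classical constructions, both of which appear in the examples of \cite{GT21}.
An irrational slope makes the identical marks recur along a single leaf, and turbulization takes care of the cylindrical end of $\sint X$. One formula performs both at once.

\begin{proof}[Proof of Theorem \ref{thm:leaf}]
Let $N$ be the double of $X$. Choose a smooth function $\rho\colon N\to\R$, with $0$ as a regular value, such that $\{\rho\geq0\}$ and $\{\rho\leq0\}$ are the two copies of $X$.
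Choose also a map $f\colon N\to\R/\Z$ whose restriction to each copy induces an isomorphism on $\pi_1$; for instance, fold $N$ onto $X$ and compose with a homotopy equivalence.

Give $N$ a real-analytic structure, and replace $\rho$ and $f$ by real-analytic maps which are $C^1$-close to the original ones \cite[Chapter 2, Section 5]{Hir76}.
This changes the two copies of $X$ by an isotopy and $f$ by a homotopy, so the properties above still hold.

Fix an irrational number $\alpha$. On the closed $5$-manifold $N\times\R/\Z$, with coordinate $\theta$ on the second factor, consider the real-analytic $1$-forms
\[
\eta=\d\theta+\alpha\,\d f,\qquad \beta=\d\rho+\rho\,\eta .
\]
The form $\beta$ has no zeros, because $\beta(\partial_\theta)=\rho$ and $\beta=\d\rho\neq0$ along $\{\rho=0\}$.
Since $\eta$ is closed, we have $\d\beta=\d\rho\wedge\eta=\beta\wedge\eta$, and so $\beta\wedge\d\beta=0$.
Thus $\ker\beta$ defines a real-analytic codimension-$1$ foliation.

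The boundary of $X$ is connected, as $H_1(X,\partial X;\Z/2)\cong H^3(X;\Z/2)=0$.
Hence $\{\rho=0\}\cong\partial X\times\R/\Z$ is a single compact leaf.

Each of the two components of its complement is a copy of $\sint X\times\R/\Z$, on which the foliation is defined by the closed form
\[
\beta/\rho=\d\theta+\d\log|\rho|+\alpha\,\d f .
\]
Let $p\colon\sint\wtd X\to\sint X$ be the covering map and $\wtd f\colon\sint\wtd X\to\R$ a lift of $f$.
The leaves in this component are the images of the immersions
\[
\sint\wtd X\longrightarrow\sint X\times\R/\Z,\qquad
x\longmapsto\bigl(p(x),\ c-\log|\rho(p(x))|-\alpha\wtd f(x)\bigr),
\]
for $c\in\R/\Z$.
A non-trivial deck transformation changes $\wtd f$ by a non-zero integer, and $\alpha$ is irrational. So these immersions are injective.
Every leaf other than $\{\rho=0\}$ is therefore diffeomorphic to $\sint\wtd X$, which is an exotic $\R^4$ by Theorem \ref{thm:cyclic}.
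\end{proof}

\begin{remark}
Each exotic leaf is dense in one of the two components above, and in particular it is not proper.
A proper leaf with finitely many ends of a transversely oriented $C^2$ codimension-$1$ foliation of a closed manifold has periodic ends \cite{MCS18b}.
We do not know whether an exotic $\R^4$ can be a proper leaf of such a foliation.
\end{remark}

\end{document}
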